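# The zeroth law of turbulence for one-dimensional isentropic gas dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional compressible Navier–Stokes equations with pressure $\kappa\rho^\gamma$, $\gamma>1$, driven by a fixed white-in-time force and without damping. We prove that invariant measures exist, that their energy is bounded uniformly in the viscosity, and that their dissipation rate stays bounded away from zero. Their inviscid limits are stationary, strictly dissipative solutions of the undamped stochastic Euler equations. The main tool is the bilinear Itô identity of Breit and Hofmanová, extended from density and momentum to all pairs of weak entropies.

## 1. Results

Let $\mathbb T=\mathbb R/\mathbb Z$. Write $\langle f\rangle=\int_{\mathbb T}f\,dx$, and $\|\cdot\|$ for the $L^2$ norm. Fix $\gamma>1$ and set
$$\theta=\tfrac{\gamma-1}2,\qquad \kappa=\tfrac{\theta^2}{\gamma},\qquad p=\kappa\rho^\gamma,\qquad e=\tfrac{p}{\gamma-1},\qquad c=\rho^\theta .$$
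Let $W=(W_i)$ be independent Brownian motions and let $\sigma=(\sigma_i)\in H^2(\mathbb T;\ell^2)$. We consider
$$\rho_t+(\rho u)_x=0,\qquad d(\rho u)+(\rho u^2+p)_x\,dt=\nu u_{xx}\,dt+\rho\,\tilde\sigma\cdot dW,\qquad \tilde\sigma=\sigma-\langle\rho\sigma\rangle, \tag{1.1}$$
in the phase space
$$\mathcal X=\{(\rho,u)\in H^1\times H^1:\ \rho>0,\ \langle\rho\rangle=1,\ \langle\rho u\rangle=0\}.$$

Without the subtraction in $\tilde\sigma$, the total momentum is a martingale, so it can be stationary only if it is constant. System (1.1) contains the two usual problems with the unmodified force $\rho\sigma\cdot dW$.

* **Walls.** If $\rho$ is even and $u,\sigma$ are odd, then $\tilde\sigma=\sigma$. This is the problem on $(0,\frac12)$ with $u=0$ at the ends. Any other interval or pressure constant reduces to it by scaling.
* **Homogeneous periodic forcing.** If $\sigma$ consists of pairs $s_i(\cos2\pi ix,\sin2\pi ix)$, then (1.1) is the unmodified system in the centre-of-mass frame. The change of frame only rotates each pair of Brownian motions.

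Let $w=u+\nu\rho_x/\rho^2$ be the effective velocity of Kanel' and Bresch–Desjardins. Define
$$E=\langle\tfrac12\rho u^2+e\rangle,\qquad H=\langle\tfrac12\rho w^2+e\rangle,\qquad V=1+E+H,\qquad \iota=\tfrac12\langle\rho|\tilde\sigma|^2\rangle .$$
Thus $E$ is the energy and $\iota\le\frac12\|\sigma\|_\infty^2$ is the rate of energy input. Throughout, $0<\nu\le\nu_0$, where $\nu_0$ is arbitrary.

**Theorem 1 (invariant measures and uniform bounds).** For each $k\ge1$ there is $C_k=C(k,\gamma,\nu_0,\|\sigma\|_\infty)$ such that every solution with data in $\mathcal X$ satisfies
$$\frac1t\,\mathbb E\int_0^tV^k\,ds\le C_k+\frac{V(0)^{k+1}}t\qquad(t\ge1). \tag{1.2}$$
System (1.1) has an invariant probability measure on $\mathcal X$, and so does the wall problem. Every invariant measure $\mu$ satisfies $\int V^kd\mu\le C_k$.

**Theorem 2 (zeroth law).** Suppose $\sigma$ is not constant in $x$. There is $\varepsilon_0>0$, independent of $\nu$, such that every invariant measure satisfies
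$$\varepsilon_0\le\nu\int\|u_x\|^2d\mu\le\tfrac12\|\sigma\|_\infty^2 .$$
Moreover, $\liminf_{t\to\infty}t^{-1}\mathbb E\int_0^t\nu\|u_x\|^2ds\ge\varepsilon_0$ for all initial data in $\mathcal X$.

Let $\eta=\frac12\rho u^2+e$ and $q=u(\eta+p)$. A martingale solution of (1.1) with $\nu=0$, in the sense of distributions, is called an *entropy solution* if
$$\mathcal D(\varphi):=\int\big\langle\eta\varphi_t+q\varphi_x+\tfrac12\rho|\tilde\sigma|^2\varphi\big\rangle dt+\int\langle\rho u\tilde\sigma\varphi\rangle\cdot dW\ \ge0\quad\text{a.s.} \tag{1.3}$$
for all $0\le\varphi\in C_c^\infty((0,\infty)\times\mathbb T)$. This is the stochastic form of the finite-energy entropy condition of Chen and Perepelitsa [CP].

**Theorem 3 (undamped Euler equations).** Let $(\rho_n,u_n)$ be stationary solutions of (1.1) with $\nu_n\to0$. Along a subsequence, $(\rho_n,\rho_nu_n)$ converges in law in $L^1_{\rm loc}([0,\infty)\times\mathbb T)\cap C([0,\infty);H^{-2})$ to a stationary martingale entropy solution of (1.1) with $\nu=0$. Its energy has finite moments of all orders, and
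$$\mathbb E\,\mathcal D(\varphi)=\varepsilon\int\varphi\,dt\quad\text{for }\varphi=\varphi(t),\qquad\text{where }\ \varepsilon=\lim_n\nu_n\mathbb E\|\partial_xu_n\|^2 .$$
If $\sigma$ is not constant, then $\varepsilon\ge\varepsilon_0>0$.

### Previous results and what is new

* Coti Zelati, Glatt-Holtz and Trivisa [CGT] constructed an invariant measure for the wall problem when the pressure is linear near vacuum. They state that the case $\rho^\gamma$, $\gamma>1$, is open. Donatelli, Pescatore and Spirito [DPS] recently reached $\gamma>1$ after adding capillarity and damping. Stationary weak solutions at fixed viscosity are known in three dimensions [BFHM]. Theorem 1 solves the problem of [CGT].
* The energy balance and Poincaré's inequality give only $\mathbb EE=O(1/\nu)$. Uniform bounds and inviscid stationary states are known for the Burgers equation and other scalar laws [EKMS, BK, DV]. I know of no such result for gas dynamics. The examples of anomalous dissipation for incompressible flow in [BD] use forces that depend on $\nu$. In Theorems 1 and 2 the force is fixed and arbitrary.
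* Berthelin and Vovelle [BV] raised the question of stationary states for the undamped stochastic Euler equations and gave numerical evidence. Kuan, Tawri and Trivisa [KTT] constructed them with linear damping and pose the undamped case as open. Theorem 3 answers this for the entropy condition (1.3).

The papers [BV, KTT] impose an inequality for a whole family of convex entropies. For the physical viscosity limit I prove only the local energy inequality, as in the deterministic theory [CP]. I make no claim about uniqueness of invariant measures.

### Method

Breit and Hofmanová [BH, §5] apply Itô's formula to $\int\rho u\cdot\Delta^{-1}\nabla\rho$. This gives stochastic versions of Lions' pressure estimate and effective flux identity. We replace density and momentum by arbitrary weak entropies of Lions, Perthame and Tadmor [LPT]. Such functionals are quantitative forms of Tartar's div–curl relation; compare [GP].

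The new step is an uncertainty principle in the velocity variable. Suppose the energy $R$ is large and little is dissipated in unit time. One family of entropy pairs shows that the velocity distribution is spread over about $\sqrt R$ unit intervals. A second family shows that a fixed fraction of it occupies far fewer intervals. So the dissipation must be large. A separate bilinear functional handles states near vacuum.

Below, $\lesssim$ and $C$ involve constants depending only on $\gamma,\nu_0,\|\sigma\|_\infty$, unless stated otherwise.

## 2. Preliminaries

Let $\chi(z)$ be the probability density on $(-1,1)$ proportional to $(1-z^2)^\lambda$, where $\lambda=\frac{3-\gamma}{2(\gamma-1)}$. Since $\lambda>-\frac12$, we have $\chi\in L^2$. A bar denotes averaging against $\chi(z)\,dz$; in particular $\overline{z^2}=\theta/\gamma$. From now on $\langle\cdot\rangle$ includes this average. Put
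$$\xi=u+cz,\qquad a=u+\theta cz .$$

The weak entropy pairs of [LPT] are $\eta_\psi=\rho\,\overline{\psi(\xi)}$ and $q_\psi=\rho\,\overline{a\psi(\xi)}$. The choice $\psi(s)=s^2/2$ gives $(\eta,q)$. Itô's formula yields
$$d\eta_\psi+\partial_x\big(q_\psi-\nu u_x\overline{\psi'(\xi)}\big)dt=\overline{\psi''(\xi)\big[\tfrac12\rho|\tilde\sigma|^2-\nu u_x(u_x+zc_x)\big]}\,dt+\rho\,\overline{\psi'(\xi)}\,\tilde\sigma\cdot dW. \tag{2.1}$$

The continuity equation gives $(\partial_t+u\partial_x)(\rho_x/\rho^2)=-u_{xx}/\rho$. Hence $dw+(uw_x+p_x/\rho)dt=\tilde\sigma\cdot dW$, and $h=\frac12\rho w^2+e$ satisfies
$$dh+\partial_x\big(u(h+p)\big)dt=\big(\tfrac12\rho|\tilde\sigma|^2-\nu c_x^2\big)dt+\rho w\,\tilde\sigma\cdot dW. \tag{2.2}$$

We work with strong solutions: $\rho\in C_tH^1$, $\rho>0$, and $u\in C_tH^1\cap L^2_tH^2$. For a.e. $x$, the pair $(\rho,u)(\cdot,x)$ is then a semimartingale, which justifies (2.1). Identities involving $w$ follow by mollifying in $x$. The commutators vanish by Friedrichs' lemma, because $u\in L^2_tC^1_x$.

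Set
$$D=\nu(\|u_x\|^2+\|c_x\|^2),\qquad P=\langle\rho u^2+p\rangle .$$
Then $\langle\rho\xi^2\rangle=2E$, the quantities $P$, $E$ and $\langle\rho(u^2+c^2)\rangle$ are comparable, and $P\ge\kappa$ by Jensen's inequality. Integrating (2.1) and (2.2) gives
$$dE=(\iota-\nu\|u_x\|^2)dt+\langle\rho u\tilde\sigma\rangle\cdot dW,\qquad dV=(2\iota-D)dt+dM,\quad d[M]\lesssim V\,dt. \tag{2.3}$$
The Burkholder–Davis–Gundy (BDG) inequality then gives
$$\mathbb E\Big(\sup_{s\le t}V+\int_0^tD\,ds\Big)^k\le C_k\,(V(0)+t)^k. \tag{2.4}$$

Let $\Gamma=1+\|u_x\|+\|c_x\|$. We will use
$$\|u\|_\infty+\|c\|_\infty+\|\sqrt\rho\,(1+c)\|_\infty\lesssim\Gamma,\qquad\|\sqrt\rho\,u\|_\infty\lesssim\sqrt E\,\Gamma,\qquad\nu\Gamma^2\lesssim1+D. \tag{2.5}$$
To prove this, note that $u$ vanishes somewhere and $\rho$ equals $1$ somewhere. Integrate $u_x$, $c_x$, and the bounds
$$|(\sqrt\rho\,c)_x|\lesssim\sqrt\rho\,|c_x|,\qquad|(\sqrt{\rho\vee1}\,u)_x|\lesssim\sqrt{1+\rho}\,|u_x|+\sqrt\rho\,|u||c_x| .$$
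In the same way,
$$\nu^2\|\log\rho\|_\infty^2\le\nu^2\langle\rho_x^2/\rho^3\rangle=\langle\rho(w-u)^2\rangle\le4V. \tag{2.6}$$

Give $\mathcal X$ the $L^2\times L^2$ metric. The sets $\mathcal X_L=\{\|\rho\|_{H^1}+\|u\|_{H^1}+\|1/\rho\|_\infty\le L\}$ are compact in it. The following lemma is standard; compare [CGT, §2].

**Lemma 2.1.** For data in $\mathcal X$, system (1.1) has a unique global strong solution. It defines a Markov semigroup $\mathcal P_t$. If $f\in C_b(\mathcal X)$, the restriction of $\mathcal P_tf$ to each $\mathcal X_L$ is continuous.

*Proof.* Here constants may depend on $\nu$ and $L$. Let $B=\sigma\cdot W\in C_tH^2$, let $\Pi$ remove the spatial mean, and put $v=\Pi(u-B)$. Then (1.1) is equivalent to the random PDE
$$\rho_t+(\rho u)_x=0,\qquad v_t=\Pi\big[\nu u_{xx}/\rho-\tfrac12(u^2+\theta c^2)_x\big],\qquad u=v+B-\langle\rho(v+B)\rangle .$$

While $\|\rho\|_{H^1}+\|1/\rho\|_\infty\le L$, testing with $-v_{xx}$ gives
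$$\tfrac d{dt}\|v_x\|^2+C^{-1}\|v_{xx}\|^2\le C(1+\|u_x\|^2)(1+\|v_x\|^2+\|B\|_{H^2}^2). \tag{2.7}$$
While two solutions stay in $\mathcal X_L$, test the difference equations with $\delta\rho$ and $\delta v$. Using $\|\delta v\|_\infty^2\le2\|\delta v\|\|\delta v_x\|$ and $|\delta u-\delta v|\le C(\|\delta\rho\|+\|\delta v\|)$, we get
$$\tfrac d{dt}(\|\delta\rho\|^2+\|\delta v\|^2)\le C(1+\|u_1\|_{H^2}^2+\|u_2\|_{H^2}^2)(\|\delta\rho\|^2+\|\delta v\|^2). \tag{2.8}$$

Local solutions come from the usual iteration between a linear transport equation and a linear parabolic equation. For short times it is bounded in $H^1$ and contracts in $L^2$.

Up to the maximal time, (2.4) and (2.6) control $\|\rho\|_{H^1}$, $\|1/\rho\|_\infty$ and $\int\|u_x\|^2dt$. So (2.7) excludes blow-up. These bounds hold in probability uniformly for data in $\mathcal X_L$. Therefore (2.8) gives uniqueness and continuity in probability on $\mathcal X_L$. The Markov property follows from uniqueness. ∎

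## 3. The two-point identity

A star denotes evaluation at a second point $(x_*,z_*)$. Let $\langle\!\langle\cdot\rangle\!\rangle$ denote the average over $x,x_*,z,z_*$. Let $\langle\cdot\rangle_\Delta$ denote the average over $x,z,z_*$ with $x_*=x$.

Let $K$ be the periodic function equal to $\frac12-x$ on $(0,1)$, so that $K'=\delta_0-1$. For a smooth function $G=G(\xi,\xi_*)$ with partial derivatives $G_1,G_2,G_{11},\dots$, define
$$I_G=\langle\!\langle K(x-x_*)\rho\rho_*G\rangle\!\rangle .$$
The choice $G=\xi$ is the functional of [BH]. Put $\omega=1+\rho+\nu(u_x^2+c_x^2)$.

**Lemma 3.1.** We have $dI_G=(\mathcal A_G-\mathcal B_G+\mathcal S_G+\mathcal R_G)\,dt+dM_G$, where
$$\mathcal A_G=\theta\langle\rho^2(\xi-\xi_*)G\rangle_\Delta,\qquad\mathcal B_G=\langle\!\langle\rho\rho_*(a-a_*)G\rangle\!\rangle,\qquad\mathcal S_G=-\nu\langle\rho u_x(G_1-G_2)\rangle_\Delta,$$
$$|\mathcal R_G|\lesssim\big\langle\!\big\langle\rho_*(\nu|u_x||G_1|+\omega|G_{11}|)+\rho(\nu|u_x|_*|G_2|+\omega_*|G_{22}|)+\rho\rho_*|G_{12}|\big\rangle\!\big\rangle,$$
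$$dM_G=\langle\!\langle K\rho\rho_*(G_1\tilde\sigma+G_2\tilde\sigma_*)\rangle\!\rangle\cdot dW .$$

*Proof.* The $(z,z_*)$-average of $\rho\rho_*G$ is a weak entropy in each of the two states. Its Itô differential is therefore the sum of two copies of (2.1) and the average of the cross variation $\rho\rho_*G_{12}\,\tilde\sigma\cdot\tilde\sigma_*\,dt$.

Multiply by $K(x-x_*)$ and integrate by parts. The fluxes give the integral of
$$\rho\rho_*(a-a_*)G-\nu u_x\rho_*G_1+\nu(u_x)_*\rho\,G_2$$
against $\delta_0(x-x_*)-1$. On the diagonal, $a-a_*=\theta(\xi-\xi_*)$. This produces $\mathcal A_G-\mathcal B_G+\mathcal S_G$. The remaining drift terms form $\mathcal R_G$. ∎

To bound the error terms we use the following facts, the last of which comes from (2.5):
$$\rho+\nu|u_x|\lesssim\omega,\qquad\langle\omega\rangle=2+D,\qquad\nu\langle\rho(1+c)|u_x|\rangle\lesssim1+D. \tag{3.1}$$

## 4. Large energy forces dissipation

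Set $\beta=\frac2{2+3\theta}\in(0,1)$ and $\alpha=\min\{\frac\beta8,\frac\theta{4\gamma}\}<\frac18$.

**Proposition 4.1.** As $R\to\infty$,
$$\mathbb P\Big(\int_0^1D\,dt\ge R^\alpha\Big)\to1,$$
uniformly over $\nu\le\nu_0$ and over data in $\mathcal X$ with $E(0)=R$.

*Proof.* Put $A=R^\alpha$. Let $\tau$ be the first time at which $t=1$, or $E\notin(R/2,2R)$, or $\int_0^tD\,ds=A$.

By (2.3), $\mathbb E|E(\tau)-R|^2\lesssim A^2+R$. So the second alternative has probability $O(1/R)$, and it suffices to show $\mathbb E\tau\to0$.

By (2.5), $\nu E\lesssim1+D$, and hence $\nu R\tau\lesssim A$. This settles the case $\nu\ge R^{-1/2}$. Assume from now on that $\nu\le R^{-1/2}$.

Let $N=C_0\sqrt R$, with $C_0=C_0(\gamma)$ to be fixed in Step 4. Choose $0\le b\in C_c^\infty(-1,1)$ whose translates $b_j=b(\cdot-j)$, $j\in\mathbb Z$, sum to $1$.

**Step 1: a density estimate.** Take $G=g(\xi-\xi_*)$ with $g(s)=s(1+s^2)^{-1/4}$. Its first and second derivatives are bounded. So on $[0,\tau]$,
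$$|I_G|\lesssim R^{1/4},\qquad|\mathcal B_G|\lesssim R^{3/4},\qquad|\mathcal S_G|+|\mathcal R_G|\lesssim1+D,\qquad[M_G]_\tau\lesssim1 .$$
On the diagonal $\xi-\xi_*=c(z-z_*)$, so $1+\mathcal A_G\gtrsim\langle\rho^2c^{3/2}\rangle$. Lemma 3.1 gives
$$S:=\int_0^\tau\langle\rho^2c^{3/2}\rangle dt,\qquad\mathbb ES^2\lesssim R^{3/2}. \tag{4.1}$$
We have $c=(\rho c^{3/2})^{2(1-\beta)/3}$. Jensen's inequality for the measure $1_{t\le\tau}\,\rho\,dx\,dt\,d\mathbb P$, which has mass at most $1$, yields
$$\mathbb E\int_0^\tau\langle\rho c\rangle dt\lesssim R^{(1-\beta)/2}. \tag{4.2}$$

**Step 2: the velocities are spread out.** Let $X_j=\int_0^\tau\langle\rho\,b_j(\xi)\rangle dt$. We claim that
$$\mathbb E\sum_{|j|\le N}X_j^2\lesssim R^{-1/2}. \tag{4.3}$$

Take $G=(\xi-j)b_j(\xi_*)$, and index the terms of Lemma 3.1 by $j$. Since $\langle\rho\xi\rangle=\langle\rho a\rangle=0$ and $\langle\rho a\xi\rangle=P$,
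$$\mathcal B_j=(P+j^2)\langle\rho\,b_j(\xi)\rangle+j\langle\rho(a-j)b_j(\xi)\rangle .$$
By the Cauchy–Schwarz inequality, $\overline{b_j(\xi)}^{\,2}\le c^{-1}\int b_j(u+cz)\chi^2dz$. Since $\chi\in L^2$ and $\sum b_j=1$,
$$\big\|\overline{b_j(\xi)}\big\|_{\ell^2_j}\lesssim(1+c)^{-1/2}.$$

On the support of $b_j(\xi)$ we have $|a-j|\lesssim1+c$. Also $|\mathcal A_j|\lesssim\langle\rho^2c(1+c)b_j(\xi)\rangle$. Minkowski's inequality, with norms over $|j|\le N$, gives
$$\|\mathcal A_j\|_{\ell^2}\lesssim1+\langle\rho^2c^{3/2}\rangle,\qquad\big\|j\langle\rho(a-j)b_j(\xi)\rangle\big\|_{\ell^2}\lesssim N\langle\rho(1+c)^{1/2}\rangle\lesssim R^{3/4}.$$

Summed over $|j|\le N$, the absolute values of $G$ and of its derivatives up to order two are $O(|\xi|+N)$. Those of $G_1$ are $O(1)$, and $G_{11}=0$. On the diagonal, those of $\nabla G$ are $O(1+c)$. By (3.1),
$$\sum|I_j|\lesssim\sqrt R,\qquad\sum(|\mathcal S_j|+|\mathcal R_j|)\lesssim\sqrt R\,(1+D),\qquad\mathbb E\sum M_j(\tau)^2\lesssim R .$$
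Since $P\gtrsim R$, Lemma 3.1 now gives
$$R\,\|X_j\|_{\ell^2}\lesssim S+R^{3/4}+\sqrt R\,A+\|M_j(\tau)\|_{\ell^2}.$$
Together with (4.1), this proves (4.3).

**Step 3: the velocity distribution varies little in time.** Let $\zeta_j(s)=(1+(s-j)^2)^{-(1+\beta)/2}$. Then $|\zeta_j'|+|\zeta_j''|\lesssim\zeta_j$ and $\sum_j\zeta_j\lesssim1$. Define
$$F_j=\sup_{t\le\tau}\langle\rho\,\zeta_j(\xi)\rangle\le1,\qquad d_j=\int_0^\tau\langle\omega\,\zeta_j(\xi)\rangle dt,\qquad Z_j=F_j+d_j .$$
Integrate (2.1) with $\psi=\zeta_j$ and apply BDG:
$$\mathbb EF_j\lesssim\langle\rho\,\zeta_j(\xi)\rangle|_{t=0}+\mathbb Ed_j+\mathbb E(F_jd_j)^{1/2}.$$
Absorb the last term by Young's inequality and sum over $j$. This gives
$$\mathbb E\sum_jZ_j\lesssim A. \tag{4.4}$$

Define also $Q_j=\int_0^\tau\langle\rho\,(c+|\xi-j|)\zeta_j(\xi)\rangle dt$. Uniformly in $\xi$, we have $\sum_{|j|\le N}|\xi-j|\zeta_j(\xi)\lesssim N^{1-\beta}$. With (4.2),
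$$\mathbb E\sum_{|j|\le N}Q_j\lesssim R^{(1-\beta)/2}. \tag{4.5}$$

**Step 4: the velocities are concentrated.** Let
$$Y_j=\int_0^\tau\big\langle\rho\,1_{\{\rho\ge1/2,\ |z-z_*|\ge1\}}\,b_j(\xi_*)\big\rangle_\Delta dt\ \le X_j .$$
At least half of the mass lies in $\{\rho\ge\frac12\}$, so $\sum_{j\in\mathbb Z}Y_j\ge2c_0\tau$ for some $c_0(\gamma)>0$. Chebyshev's inequality gives $\sum_{|j|>N}X_j\le4R\tau/(N-1)^2$. We fix $C_0$ so large that
$$\sum_{|j|\le N}Y_j\ge c_0\tau. \tag{4.6}$$

Now take $G=g(\xi-\xi_*)b_j(\xi_*)$ with $g(s)=s(1+s^2)^{-1-\beta/2}$, and again index by $j$. The integrand of $\mathcal A_j$ is nonnegative. On the set defining $Y_j$, the number $s=\xi-\xi_*$ satisfies $c\le|s|\le2c$. There $\rho\,sg(s)\gtrsim\rho^{1-\beta\theta}\gtrsim1$, because $\beta\theta<1$. Hence
$$Y_j\lesssim\int_0^\tau\mathcal A_j\,dt .$$

The function $G$ and its derivatives up to order two are $O(\zeta_j(\xi)\zeta_j(\xi_*))$. Moreover $|a-a_*|\lesssim c+|\xi-j|+c_*+|\xi_*-j|$. Each double integral in Lemma 3.1 is therefore bounded by a sum of products of single integrals:
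$$\sup_{t\le\tau}|I_j|+\int_0^\tau|\mathcal R_j|dt+[M_j]_\tau^{1/2}\lesssim Z_j^2,\qquad\int_0^\tau|\mathcal B_j|dt\lesssim Z_jQ_j .$$
Consequently $Y_j\lesssim y_j+\int_0^\tau|\mathcal S_j|dt$, where $y_j=Z_j^2+Z_jQ_j+|M_j(\tau)|$.

BDG with exponent $\frac12$ gives $\mathbb E|M_j(\tau)|^{1/2}\lesssim\mathbb EZ_j$. By (4.4), (4.5) and the Cauchy–Schwarz inequality,
$$\mathbb E\sum_{|j|\le N}y_j^{1/2}\lesssim A\,R^{(1-\beta)/4}. \tag{4.7}$$

Finally, $\sqrt\rho\,c=\rho^{\gamma/2}$, so (2.5) gives $\|\rho\|_\infty^{1/2}\lesssim\Gamma^{1/\gamma}$. Thus
$$\sum_j|\mathcal S_j|\lesssim\nu\langle\rho|u_x|\rangle\lesssim\nu\Gamma^{1+1/\gamma}\lesssim\nu^{\theta/\gamma}(1+D). \tag{4.8}$$

**Step 5: conclusion.** Since $Y_j\le X_j$, we have $Y_j\lesssim y_j^{1/3}X_j^{2/3}+\int_0^\tau|\mathcal S_j|dt$. Sum over $|j|\le N$. Hölder's inequality, (4.3) and (4.6)–(4.8) give
$$\mathbb E\tau\lesssim\Big(\mathbb E\sum y_j^{1/2}\Big)^{2/3}\Big(\mathbb E\sum X_j^2\Big)^{1/3}+\nu^{\theta/\gamma}A\lesssim A^{2/3}R^{-\beta/6}+AR^{-\theta/(2\gamma)} .$$
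By the choice of $\alpha$, the right side tends to zero. ∎

## 5. States near vacuum

It remains to treat states for which $V$ is large while $E$ is much smaller. They need a longer time.

**Proposition 5.1.** Let $T=\lceil R^{2/3}\rceil$. As $R\to\infty$,
$$\mathbb P\Big(\int_0^TD\,dt\ge TR^{1/16}\Big)\to1,$$
uniformly over $\nu\le\nu_0$ and over data with $V(0)=R$ and $E(0)\le R^{1/2}$.

*Proof.* Put $\Psi=\nu\log\rho+K*(\rho u)$ and $\phi=h-\eta=\frac12\rho(w^2-u^2)$. Then $\Psi_x=\rho w$, and $\|\Psi\|_\infty\lesssim\sqrt V$ by (2.6). From (1.1), (2.1) and (2.2),
$$d\Psi+u\Psi_x\,dt=(P-p)\,dt+K*(\rho\tilde\sigma)\cdot dW,$$
$$d\phi+(u\phi+\nu uu_x)_x\,dt=\nu(u_x^2-c_x^2)\,dt+\rho(w-u)\tilde\sigma\cdot dW .$$
So $J=\langle\Psi\phi\rangle$ satisfies $|J|\lesssim V^{3/2}$. Its noise coefficient is $O(V)$, and its drift is
$$P(H-E)-\langle p\phi\rangle+\nu\langle\rho wuu_x\rangle+\nu\langle\Psi(u_x^2-c_x^2)\rangle+\langle\rho(w-u)\tilde\sigma\cdot K*(\rho\tilde\sigma)\rangle .$$

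Note that $p\phi=\frac{\nu\theta}{2\gamma}\rho\,c\,c_x(w+u)$. By (2.5),
$$|\langle p\phi\rangle|\lesssim\nu\|\sqrt\rho\,c\|_\infty\|c_x\|\sqrt V\lesssim\sqrt V(1+D),$$
$$\nu|\langle\rho wuu_x\rangle|\lesssim\nu\|\sqrt\rho\,u\|_\infty\|u_x\|\sqrt V\lesssim\sqrt{VE}\,(1+D).$$
The last two terms of the drift are $O(\sqrt V(1+D))$. Hence the drift of $J$ equals
$$P(H-E)+O\big(\sqrt{VE}\,(1+D)\big). \tag{5.1}$$

Let $\tau$ be the first time at which $t=T$, or $V\notin(R/2,2R)$, or $E=R^{3/4}$, or $\int_0^tD\,ds=TR^{1/16}$. For large $R$ we have $P(H-E)\ge\kappa R/4$ on $[0,\tau]$. Taking expectations in (5.1),
$$R\,\mathbb E\tau\lesssim R^{3/2}+R^{7/8}\,TR^{1/16}=o(RT).$$
So $\mathbb P(\tau=T)\to0$. By (2.3),
$$\mathbb E\,E(\tau)\lesssim T=o(R^{3/4}),\qquad\mathbb E|V(\tau)-R|\lesssim TR^{1/16}+\sqrt{RT}=o(R).$$
Thus the second and third alternatives also have probability tending to zero, and the fourth has probability tending to one. ∎

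## 6. Proof of Theorem 1

We use a drift inequality with a state-dependent time step, in the spirit of [MT]. For data with $V(0)=R$, let $T=1$ if $E(0)>R^{1/2}$, and $T=\lceil R^{2/3}\rceil$ otherwise.

By Propositions 4.1 and 5.1, $\int_0^TD\,dt\ge TR^{\alpha/2}$ with probability tending to $1$. By (2.3), (2.4) and Doob's inequality, $\sup_{t\le T}|M|\le R/4$ with probability tending to $1$. On both events, $V\ge R/2$ until $\int_0^t D\,ds$ reaches $TR^{\alpha/2}=o(R)$. So for large $R$,
$$\mathbb E\int_0^TV^kD\,dt\ge\tfrac12(R/2)^k\,TR^{\alpha/2}.$$

Itô's formula for $V^{k+1}$ and (2.4) give
$$\mathbb EV(T)^{k+1}+\mathbb E\int_0^TV^kdt\le R^{k+1}+C_kTR^k-\mathbb E\int_0^TV^kD\,dt .$$
For large $R$ the last term dominates $C_kTR^k$. Hence, for all data in $\mathcal X$,
$$\mathbb EV(T)^{k+1}+\mathbb E\int_0^TV^kdt\le V(0)^{k+1}+C_k .$$
Iterate this $n$ times, using the Markov property at the resulting integer-valued stopping times. Each step lasts at least one unit of time, so $\mathbb E\int_0^nV^kdt\le V(0)^{k+1}+C_kn$. This proves (1.2).

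Let $\mu_t$ be the time average over $[0,t]$ of the laws of a solution. We have $\mathbb E\int_0^tD\,ds\le V(0)+Ct$. Together with (1.2) and (2.6), this shows for fixed $\nu$ that
$$\sup_{t\ge1}\mu_t(\mathcal X\setminus\mathcal X_L)\to0\quad\text{as }L\to\infty .$$
By Prokhorov's theorem, every sequence $t_n\to\infty$ has a subsequence along which $\mu_{t_n}\rightharpoonup\mu$, a probability measure on $\mathcal X$.

Let $f\in C_b(\mathcal X)$. By Lemma 2.1 and Tietze's theorem, $\mathcal P_sf$ agrees on $\mathcal X_L$ with a continuous function bounded by $\|f\|_\infty$. Therefore $\int\mathcal P_sf\,d\mu_{t_n}\to\int\mathcal P_sf\,d\mu$. Since $|\int(\mathcal P_sf-f)\,d\mu_t|\le2s\|f\|_\infty/t$, the measure $\mu$ is invariant. The wall symmetry is a closed condition and is preserved by uniqueness, so the construction applies to the wall problem too.

Finally, let $\mu$ be any invariant measure. Then
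$$\int V^k\wedge L\,d\mu=\int\frac1t\int_0^t\mathcal P_s(V^k\wedge L)\,ds\,d\mu .$$
By (1.2) and Fatou's lemma for bounded functions, the upper limit of the right side as $t\to\infty$ is at most $C_k$. Let $L\to\infty$. ∎

## 7. Third moments and the proof of Theorem 2

**Lemma 7.1.** Every stationary solution satisfies $\mathbb E\langle\rho|u|^3+\rho c^3+\rho^2c^3\rangle\lesssim1$.

*Proof.* Let $Y\ge1$ denote a random variable, changing from line to line, all of whose moments are bounded uniformly in $\nu$. By Theorem 1 and (2.4), $\sup_{[0,1]}V+\int_0^1D\,dt\le Y$. Put
$$S_1=\int_0^1\langle\rho^2c^3\rangle dt,\qquad S_2=\int_0^1\langle\rho(|u|^3+c^3)\rangle dt .$$
Both are finite and at least $1$. Let $f(s)=s\sqrt{1+s^2}$, a smooth version of the function $s|s|$ used in [LPT, CP].

First take $G=f(\xi-\xi_*)$ in Lemma 3.1. By (2.5), (3.1) and BDG, the terms $I_G$, $\mathcal S_G$, $\mathcal R_G$ and $M_G$ contribute at most $Y$. Also $\mathcal A_G\gtrsim\langle\rho^2c^3\rangle$ and $|\mathcal B_G|\lesssim\langle\rho(|u|^3+c^3)\rangle$. Thus
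$$S_1\lesssim S_2+Y. \tag{7.1}$$

Next take $G=f(\xi)g(\xi_*)$ with $g(s)=(1+s^2)^{-2}$. The terms $I_G$, $\mathcal R_G$ and $M_G$ again contribute at most $Y$. We have
$$\mathcal B_G=\langle q_f\rangle\langle\eta_g\rangle-\langle\eta_f\rangle\langle q_g\rangle .$$
The last product is $O(E^{3/2})$, and Jensen's inequality gives $\langle\eta_g\rangle\ge(1+2E)^{-2}$.

Since $f$ is odd and $f'(s)\ge|s|$, we have $u\,\overline{f(\xi)}\ge|u|^3/2$ and $\overline{zf(\xi)}\ge c^2\,\overline{|z|^3}/2$. Hence $q_f\gtrsim\rho(|u|^3+c^3)$.

On the diagonal $1+\xi^2\lesssim1+\xi_*^2+c^2$. Also $|g'|\lesssim g$, and $\overline{g(\xi)}\lesssim c^{-1/2}$ because $\chi,g\in L^2$. Therefore
$$|\mathcal A_G|\lesssim\langle\rho^2(c+c^{5/2})\rangle,\qquad|\mathcal S_G|\lesssim\nu\langle\rho(1+c^{3/2})|u_x|\rangle\lesssim\sqrt D\,\langle\rho^2c^3\rangle^{1/2}.$$
Lemma 3.1 and Hölder's inequality give $S_2\le YS_1^r$ with $r=\frac{4+5\theta}{4+6\theta}\in(\frac12,1)$. With (7.1), this implies $S_1+S_2\le Y$. Stationarity finishes the proof. ∎

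*Proof of Theorem 2.* For a stationary solution, (2.3) gives $\nu\mathbb E\|u_x\|^2=\mathbb E\iota=:\varepsilon$. This proves the upper bound.

For the lower bound, constants may depend on $\sigma$. Since $\sigma\in C^1$ is not constant, there is an interval $I$ on which $|\sigma(x)-\sigma(x_*)|\gtrsim|x-x_*|$. Let $m_I=\int_I\rho\,dx$.

We have $\iota=\frac14\langle\!\langle\rho\rho_*|\sigma-\sigma_*|^2\rangle\!\rangle$. Splitting $I\times I$ at $|x-x_*|=r$ gives $m_I^2\lesssim r\langle\rho^2\rangle+\iota/r^2$. Take expectations, use Lemma 7.1, and optimize in $r$:
$$\mathbb Em_I\lesssim\varepsilon^{1/6}.$$

Fix $0\le\varphi\in C_c^\infty(I)$ with $\langle\varphi\rangle=1$. Test the momentum equation with a periodic primitive of $\varphi-1$ and take expectations. By Hölder's inequality and Lemma 7.1,
$$\kappa\le\mathbb EP=\mathbb E\langle(\rho u^2+p-\nu u_x)\varphi\rangle\lesssim(\mathbb Em_I)^{1/3}+\varepsilon^{1/2}\lesssim\varepsilon^{1/18}+\varepsilon^{1/2}.$$
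So $\varepsilon\ge\varepsilon_0>0$.

For arbitrary data, (2.3) and (1.2) give $\mathbb EV(t)^2=O(t)$, and hence $\mathbb EE(t)/t\to0$. By (2.3), the averaged dissipation is $\int\iota\,d\mu_t+o(1)$. The function $\iota$ is bounded and continuous, and all limit points of $\mu_t$ are invariant. The last assertion follows. ∎

## 8. Proof of Theorem 3

We use three published results.

* **Compactness** [CP, §§5–8]. Let $(\rho_n,u_n)$ be deterministic functions on $(0,T)\times\mathbb T$, with $\rho_n>0$ and with $\rho_n^{\gamma+1}+\rho_n^{\gamma+\theta}+\rho_n|u_n|^3$ bounded in $L^1$. Suppose $\partial_t\eta_\psi+\partial_xq_\psi$ is precompact in $H^{-1}_{\rm loc}$ for each $\psi\in C_c^2$. Then a subsequence of $(\rho_n,\rho_nu_n)$ converges a.e. and in $L^1$.
* **Murat's lemma** [Mu]. Suppose a sequence is bounded in $W^{-1,r}$ for some $r>2$, and is the sum of an $L^1$-bounded sequence and an $H^{-1}_{\rm loc}$-precompact sequence. Then it is precompact in $H^{-1}_{\rm loc}$.
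* **Stochastic integrals** [DGT, Lemma 2.1]. Suppose Wiener processes converge uniformly on $[0,T]$, and adapted integrands converge in $L^2(0,T;\ell^2)$, both in probability. Then the stochastic integrals converge in probability in $L^2(0,T)$.

**Tightness.** Fix $T$. For $\psi\in C_c^\infty$, equation (2.1) reads
$$\partial_t\eta_\psi+\partial_xq_\psi=\partial_x\big(\nu u_x\overline{\psi'(\xi)}\big)+O(\omega)+\partial_tN_\psi,\qquad N_\psi=\int_0^t\rho\,\overline{\psi'(\xi)}\,\tilde\sigma\cdot dW. \tag{8.1}$$
Since $\mathbb E\langle\rho^2\rangle\lesssim1$, Itô's isometry gives $\mathbb E\|N_\psi(t)-N_\psi(s)\|^2\le C_\psi|t-s|$. So $N_\psi$ is bounded in $L^2(\Omega;H^{1/4}(0,T;L^2))$, uniformly in $n$.

If $\operatorname{supp}\psi\subset[-L,L]$, then
$$|\eta_\psi|+|q_\psi|\le C_L\|\psi\|_\infty\,\rho(1+c),\qquad(\rho(1+c))^r\lesssim1+\rho^2c^3,\quad r=\tfrac{2+3\theta}{1+\theta}>2. \tag{8.2}$$
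Fix a countable family $\psi_i\in C_c^\infty$ that approximates each element of $C_c^2$ uniformly, with bounded supports.

By Chebyshev's inequality, there are events $\Omega_n$, with $\inf_n\mathbb P(\Omega_n)$ as close to $1$ as we wish, on which
$$\int_0^T\big(D+\langle\rho|u|^3+\rho^2c^3\rangle\big)dt\qquad\text{and each}\qquad\|N_{\psi_i}\|_{H^{1/4}_tL^2_x}$$
are bounded independently of $n$. A single law is tight, so we may also assume that for each $n$ the paths from $\Omega_n$ form a precompact subset of $L^1$.

Take any sequence of paths from $\Omega_n$ with $n\to\infty$. In (8.1) with $\psi=\psi_i$, the first term on the right tends to zero in $H^{-1}$. The second is bounded in $L^1$. The third is bounded in $H^{-3/4}_{\rm loc}$, hence precompact in $H^{-1}_{\rm loc}$. Murat's lemma applies for each $\psi_i$, and (8.2) extends its conclusion to all $\psi\in C_c^2$.

The compactness theorem now shows that the union over $n$ of these sets of paths is precompact in $L^1$. Thus the laws of $(\rho_n,\rho_nu_n)$ are tight in $L^1((0,T)\times\mathbb T)$.

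They are also tight in $C([0,T];H^{-2})$. Indeed, the unknowns are bounded in probability in $L^\infty_tL^1_x$, and $L^1$ embeds compactly in $H^{-2}$. The fluxes in (1.1) are bounded in probability in $L^2_tL^1_x$. The noise coefficient has bounded Hilbert–Schmidt norm in $H^{-1}$. Kolmogorov's criterion and the Arzelà–Ascoli theorem apply.

**The limit.** By Skorokhod's theorem, we may assume along a subsequence that $(\rho_n,\rho_nu_n,W_n)\to(\rho,m,W)$ almost surely, for all $T$. Stationarity passes to the limit. So does the independence of the increments of $W$ from the past of $(\rho,m,W)$.

By Fatou's lemma, $m=0$ a.e. on $\{\rho=0\}$, so we may write $m=\rho u$. The moment bounds on $E$ and the bound of Lemma 7.1 persist for the same reason.

Let $\Phi(u,c)$ be continuous with growth of order less than three. Then
$$\rho_n\Phi(u_n,c_n)\to\rho\,\Phi(u,c)\quad\text{in }L^1(\Omega\times(0,T)\times\mathbb T). \tag{8.3}$$
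Indeed, on $\{\rho>0\}$ there is convergence in measure. Hölder's inequality and Lemma 7.1 give both uniform integrability and convergence to zero on $\{\rho=0\}$.

The stochastic integrands in (1.1) and below are bounded by a constant times $\sqrt E$. By (8.3) they converge in $L^2(\Omega\times(0,T);\ell^2)$. Since $\nu_n\partial_xu_n\to0$ in $L^2$, the limit solves (1.1) with $\nu=0$.

**The energy inequality.** The energy flux is cubic, so (8.3) does not apply to it directly. For $0<\delta\le\frac14$, define $\psi_\delta$ by
$$\psi_\delta''(s)=(1+s^2)^{-\delta},\qquad\psi_\delta(0)=\psi_\delta'(0)=0 .$$
Since $\bar z=0$ and $|\xi|\le|u|+c$,
$$\big|\overline{z\psi_\delta''(\xi)}\big|\le\overline{|\psi_\delta''(\xi)-\psi_\delta''(|u|+c)|}\le2\delta\;\overline{\log\frac{|u|+c}{|\xi|}}\lesssim\delta .$$
For the last bound, normalize $|u|+c=1$. If $c\le\frac14$, then $|\xi|\ge\frac12$. Otherwise use $\chi\in L^2$ and $\log|\cdot|\in L^2_{\rm loc}$.

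By (2.5), we also have $\nu\langle|u_x\psi_\delta'(\xi)|\rangle\lesssim\nu\Gamma^{2-2\delta}\lesssim\nu^\delta(1+D)$.

Let $\mathcal D_\delta^n(\varphi)$ be the expression in (1.3) for the $n$-th solution, with $(\eta,q,\rho u)$ replaced by $(\eta_{\psi_\delta},q_{\psi_\delta},\rho\,\overline{\psi_\delta'(\xi)})$. Test (2.1) with $\varphi\ge0$. Use $0\le\psi_\delta''\le1$, the last two bounds, and $\mathbb ED\lesssim1$. The negative part then satisfies
$$\mathbb E\,\mathcal D_\delta^n(\varphi)^-\le C_\varphi(\delta+\nu_n^\delta).$$
The flux $q_{\psi_\delta}$ has growth of order $3-2\delta$, so (8.3) and Fatou's lemma let us send $n\to\infty$. We then send $\delta\to0$, using dominated convergence and the third moments of the limit. This gives $\mathbb E\,\mathcal D(\varphi)^-=0$, which is (1.3).

Finally, for $\varphi=\varphi(t)$, stationarity gives $\mathbb E\mathcal D(\varphi)=\mathbb E\iota(\rho)\int\varphi\,dt$. Moreover,
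$$\mathbb E\iota(\rho)=\lim_n\mathbb E\iota(\rho_n)=\lim_n\nu_n\mathbb E\|\partial_xu_n\|^2 .$$
Theorem 2 gives the lower bound. ∎
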